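\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[top=3cm, bottom=3cm, left=2.3cm, right=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CB}{\mathscr{B}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
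\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Ground states of singular elliptic PDEs in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a canonical solution in law, on the whole space and at every coupling strength, for a class of singular elliptic PDEs of gradient type. The class contains a stationary non-linear Anderson model with white noise in dimensions two and three, and the standard models of an elastic interface in a Gaussian random medium. We show that the ground states converge when the ultraviolet and infrared cutoffs are removed in any order, and that the limit is Euclidean invariant and ergodic. On the lattice the infinite volume limit exists in every dimension. The proofs use no expansion and no smallness. They rest on the log-concavity of the noise seen from the solution.
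\end{abstract}

\section{Introduction}

This paper is about singular PDEs in a regime where no contraction argument is available. We consider
\begin{equation}\label{eq:main}
   -\Delta u(x) = \beta\, \nabla_y W(x,u(x)), \qquad u\colon \R^d \to \R^n,
\end{equation}
where $\beta>0$ is arbitrary and $W(x,y)$ is a centered Gaussian field which is white in $x$ and has stationary increments in $y$. The law of $W$ is given by a spectral measure $\mu$ on $\R^n\setminus\{0\}$, on which our only assumption is
\begin{equation}\label{eq:mu}
   \int (|p|^2+|p|^4)\,\mu(\dd p)<\infty .
\end{equation}
Since $\beta$ is free, we normalize $\mu$ so that $\Sigma=\int p\otimes p\,\mu(\dd p)\le \mathrm{Id}$. Here are the examples that we have in mind.
\begin{enumerate}
\item The stationary non-linear Anderson model (\textsc{pam}), with $n=1$ and $\mu=\delta_1$:
\[
   -\Delta u = \beta\,(\cos(u)\,\xi_2-\sin(u)\,\xi_1),
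\]
where $\xi_1,\xi_2$ are independent white noises. It is the Cardy--Ostlund model~\cite{CO82} for $d=2$ and the Bragg glass model~\cite{GL95} for $d=3$, both at zero temperature.
\item The interface in a random bond medium (\textsc{bond}), for example $\mu(\dd p)=c\,e^{-|p|^2}\dd p$. The potential has short range correlations in $y$.
\item The interface in a random field (\textsc{field}), for example $n=1$ and $\mu(\dd p)=c\,p^{-2}e^{-p^2}\dd p$. The force has short range correlations, and the potential grows like a Brownian motion in $y$.
\item The versions of these models on $\Z^d$, for any $d\ge1$ (\textsc{lattice}).
\end{enumerate}

For $d=2,3$ the expected regularity of $u$ is just below $2-d/2$ and that of the noise is just below $-d/2$, so the right hand side of~\eqref{eq:main} is an ill-defined product. Paracontrolled distributions~\cite{GIP15} and regularity structures~\cite{Hai14} were designed for such products. They produce solutions by a fixed point argument, which for an elliptic equation needs a small coupling or a small domain. On large domains the energy associated with~\eqref{eq:main} is not convex, and one expects a very large number of critical points. The natural one to select is the ground state. The question is then whether the ground state has a limit when the cutoffs are removed, and whether the limit depends on the way in which they are removed.

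Our results can be summarized as follows. Let $\T^d_L$ be the torus of side $L$. For $m\in[1/L,1]$ and $K\ge1$, let $u_{L,m,K}$ be the almost surely unique maximizer of
\[
   u\mapsto \beta\int_{\T_L^d} W(\dd x,u(x)) - \frac12\int_{\T^d_L}\big(|\nabla u|^2+m^2|u|^2\big)\,\dd x
\]
among the trigonometric polynomials with frequencies $|k|\le K$.

\begin{theorem}\label{thm:intro}
Let $d\le3$, $n\ge1$ and $\beta>0$, and assume~\eqref{eq:mu}.
\begin{enumerate}[i.]
\item For fixed $L$ and $m$, the functions $u_{L,m,K}$ converge in $L^2(\Omega;L^2(\T^d_L))$ as $K\to\infty$.
\item There is a random tempered distribution $f$ on $\R^d$ such that, as $L,K\to\infty$ and $m\to0$ with no constraint other than $mL\ge1$,
\[
   \langle u_{L,m,K},\varphi\rangle \longrightarrow \beta\,\langle f,(-\Delta)^{-1}\varphi\rangle \qquad\text{in law.}
\]
This holds for every $\varphi\in C_c^\infty(\R^d;\R^n)$ with vanishing mean, and also vanishing first moments if $d\le 2$.
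\item The same $f$ is the limit in law of $-\beta^{-1}\Delta u$, where $u$ is the massless ground state in a large cube with Dirichlet boundary conditions, seen from a uniformly chosen point.
\item The law of $f$ is invariant under all isometries of $\R^d$, it is ergodic, and it satisfies the Poincar\'e inequality of white noise.
\item The rescaled field $\varepsilon^{d/2}f(\varepsilon\,\cdot)$ converges in law to a white noise with covariance $\Sigma$ as $\varepsilon\to0$, and to zero as $\varepsilon\to\infty$.
\end{enumerate}
\end{theorem}

Thus $u$ converges modulo constants for $d=3$, and modulo affine functions for $d\le2$. Point~v.\ shows that the limit is not trivial. At small scales it behaves like the solution of the linear equation $-\Delta u=\beta\nabla_yW(x,0)$, and at large scales it does not, however small $\beta$ is. No counterterm appears in the equation. This agrees with~\cite{GIP15}, because the correction $\sum_i F_i'F_i$ found there for a non-linearity $\sum_iF_i(u)\xi_i$ vanishes when $\sum_i F_i^2$ is constant.

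The theorem follows from two estimates which make no reference to the Laplacian. Write the equation as $u=G\,\nabla_yW(\cdot,u)$ for a positive operator $G$. Theorem~\ref{thm:continuum} shows that the ground state is well defined, and continuous in $G$, on the whole cone of positive Hilbert--Schmidt operators. Theorem~\ref{thm:stability} shows that two operators $G$ and $G'$ lead to nearly the same local statistics as soon as
\[
   \Tr\log\big(1+(G-G')^2\big)
\]
is small compared to the volume. Small eigenvalues enter this quantity through their squares and large ones only through their logarithms. For $G=(-\Delta)^{-1}$ its density is a multiple of $\int\log(1+|k|^{-4})\,\dd k$. The integral converges at infinity exactly in the subcritical dimensions $d\le3$, and it always converges at the origin. So a single estimate removes both cutoffs.

The method has limits. It needs a Gaussian potential with stationary increments and a quadratic elastic energy. We regularize the operator $G$ and not the noise, and we do not compare the two procedures. On the whole space we prove convergence of the law averaged over the noise, and we do not claim that the limit is a function of the noise. We do not determine the large scale roughness of $u$.

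\paragraph{Relevant literature.}
The parabolic equation $(\partial_t-\Delta)u=F(u)\xi$ was solved locally in time in~\cite{GIP15,Hai14}. Global solutions were obtained in~\cite{CFW24}, on the whole plane in~\cite{SZZ26}, and for scalar equations on the torus in the full subcritical regime in~\cite{ES26,SS26}. These results concern the Cauchy problem and do not select a stationary state. Singular elliptic equations with a coercive non-linearity were solved on the whole space in~\cite{GH19}. Minimizers of a singular non-convex energy on the torus were constructed in~\cite{IORT23}.

The works closest to ours are those of Dembin, Elboim, Hadas and Peled~\cite{DEHP24,DEP25} on the lattice model. They estimate the height and the energy fluctuations of the ground state. A one-dimensional problem with a Brownian potential is studied in~\cite{OPW25}. Like these authors, we rely on the invariance of the noise under the shifts $y\mapsto y+w(x)$, which is known in physics as statistical tilt symmetry~\cite{SVBO88}. The proof of the large scale part of point~v.\ is an argument of Imry--Ma type in the spirit of~\cite{DEHP24}.

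\paragraph{Alternative approaches.}
Compactness gives infinite volume limits of disordered systems along subsequences~\cite{AW90}, but it does not identify them. For gradient models uniqueness is known when the energy is uniformly convex~\cite{FS97,CK15}. For $d=n=1$ one can use the ordering of minimizing curves~\cite{BCK14}, and in the limit $n\to\infty$ there are exact formulas~\cite{BBM24}. We are not aware of an earlier proof that the infinite volume limit exists for the non-convex models above when $d\ge2$.

We use convexity of a different kind. Although the energy is not convex, the law of the noise seen from the ground state is log-concave. A precursor is the theorem of Balabdaoui and Wellner~\cite{BW14} that the location of the maximum of a Brownian motion minus a parabola has a log-concave density, which they deduce from explicit formulas. The idea of turning a small entropy per unit volume into closeness of local statistics goes back to Marton~\cite{Mar96} and Talagrand~\cite{Tal96}.

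\paragraph{Plan of the paper.}
Section~\ref{sec:seen} studies the noise seen from the solution. Section~\ref{sec:continuum} constructs the ground state in finite volume. Section~\ref{sec:local} proves the stability of local statistics, and Section~\ref{sec:infinite} applies it to the infinite volume limit. Appendix~\ref{sec:app} collects the facts on log-concave measures that we use. No result on singular PDEs is needed.

\paragraph{Notation and conventions.}
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ which does not depend on the quantities being varied. The Hilbert--Schmidt and operator norms are $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\op}$. For a symmetric Hilbert--Schmidt operator $A$ we set
\[
   \ell(A)=\Tr\log(1+A^2)\le\|A\|_{\HS}^2 .
\]
The orthogonal projection onto a subspace $\cY$ is $P_\cY$. The quadratic Wasserstein distance between the laws of two random vectors is $\cW(\cdot,\cdot)$. A probability measure on a finite-dimensional Euclidean space is called \emph{contractive} if it is the image of the standard Gaussian measure on that space under a $1$-Lipschitz map.

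\section{The noise seen from the solution}\label{sec:seen}

\subsection{The potential and its symmetries}

Let $X$ be a finite measure space such that $\cH=L^2(X;\R^n)$ is separable. Let $\xi_1,\xi_2$ be independent white noises on $X\times\R^n$ with intensity $\dd x\,\mu(\dd p)$. For a bounded function $u\in\cH$ and for $g\in\cH$, the potential $V(u)=\int W(\dd x,u(x))$ and the force $\nabla V(u)$ are defined by
\begin{align*}
   V(u)&=\int\big(\cos(p\cdot u(x))-1\big)\,\dd\xi_1+\int\sin(p\cdot u(x))\,\dd\xi_2,\\
   \langle\nabla V(u),g\rangle&=\int p\cdot g(x)\,\big[\cos(p\cdot u(x))\,\dd\xi_2-\sin(p\cdot u(x))\,\dd\xi_1\big].
\end{align*}
With $\psi(y)=2\int(1-\cos(p\cdot y))\,\mu(\dd p)\le|y|^2$ we have
\begin{equation}\label{eq:variances}
   \Var\big(V(u+w)-V(u)\big)=\int_X\psi(w(x))\,\dd x,\qquad \Var\langle\nabla V(u),g\rangle=\int_X g\cdot\Sigma g\le\|g\|^2 .
\end{equation}
Rotating the pair $(\xi_1,\xi_2)$ by the angle $p\cdot w(x)$, or changing the sign of $\xi_2$, does not change its law. Therefore, for every bounded $w$,
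\begin{equation}\label{eq:symmetry}
   \big(V(w+\cdot)-V(w),\,\nabla V(w+\cdot)\big)\overset{\mathrm{law}}{=}(V,\nabla V)\overset{\mathrm{law}}{=}\big(V(-\,\cdot),\,-\nabla V(-\,\cdot)\big).
\end{equation}

We only evaluate these fields on a finite-dimensional space $E$ of bounded functions. By~\eqref{eq:mu}, the variance of $\langle\nabla V(u)-\nabla V(u'),g\rangle$ is at most $C\|u-u'\|_\infty^2\|g\|^2$. So Kolmogorov's criterion gives a version of $\langle\nabla V(\cdot),g\rangle$ which is continuous on $E$, and $V$ has a $C^1$ version with gradient $P_E\nabla V$. This gradient is stationary, so its suprema over unit cubes all have the same Gaussian tails. It follows that
\begin{equation}\label{eq:growth}
   |P_E\nabla V(u)|\le N(1+\|u\|)^{1/4},\qquad |V(u)|\le N(1+\|u\|)^{5/4},\qquad u\in E,
\end{equation}
for a random variable $N$ with moments of all orders.

\subsection{Log-concavity and comparison}

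The next lemma is the basis of everything that follows. We state it for a general Gaussian field on a finite-dimensional Euclidean space $E$. Let $\CB$ be the separable Banach space of continuous functions on $E$ which are $o(|u|^{3/2})$ at infinity, with the corresponding weighted supremum norm. We identify a symmetric matrix $Q$ with the quadratic form $Q(u)=u\cdot Qu$.

\begin{lemma}\label{lem:key}
Let $(V,Y)$ be a centered continuous Gaussian field on $E$ with values in $\R\times\cY$, where $\cY$ is a finite-dimensional Euclidean space. Assume that $V\in\CB$, that the covariance of $Y(0)$ is at most the identity, and that $(V(u+\cdot)-V(u),Y(u+\cdot))$ has the law of $(V,Y)$ for every $u\in E$.
\begin{enumerate}[i.]
\item For $Q>0$, the function $V-\frac12Q$ almost surely has a unique maximizer $u_Q$. The law $\nu_Q$ of $Y(u_Q)$ is contractive.
\item Let $U\in C^2(E)$ satisfy $0<Q_-\le\nabla^2U\le Q_+$. Then, on an extension of the probability space, there is a maximizer $u$ of $V-U$ such that
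\[
   \mathrm{Law}(Y(u))\le\frac{\det Q_+}{\det Q_-}\,\nu_{Q_+}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w\mapsto\max_u[V(u)-\frac12Q(u)+u\cdot Qw]$ is finite and convex. So it is differentiable at almost every $w$, and at such $w$ the maximizer is unique. By the invariance of $V$, the probability that the maximizer is unique does not depend on $w$. By Fubini's theorem this probability is one.

For $T>0$, let $\phi_T$ be a random point whose conditional density given $(V,Y)$ is proportional to $e^{(V-U)/T}$. For a measurable $h\ge0$ we have
\begin{align*}
   \E[h(Y(\phi_T))]&=\int_E\E\bigg[\frac{h(Y(u))}{\int_E e^{(V(u+v)-V(u)-U(u+v)+U(u))/T}\,\dd v}\bigg]\dd u\\
   &=\int_E\E\bigg[\frac{h(Y(0))}{\int_E e^{(V(v)-U(u+v)+U(u))/T}\,\dd v}\bigg]\dd u,
\end{align*}
where we used the invariance for each fixed $u$. Define
\[
   \varrho_Q(z,V)=\Big(\int_Ee^{(V(v)-z\cdot v-\frac12Q(v))/T}\,\dd v\Big)^{-1},\qquad (z,V)\in E\times\CB .
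\]
We have $U(u+v)-U(u)\le\nabla U(u)\cdot v+\frac12Q_+(v)$. Moreover, $u\mapsto\nabla U(u)$ is a diffeomorphism of $E$ with Jacobian at least $\det Q_-$. Hence
\begin{equation}\label{eq:palm}
   \E[h(Y(\phi_T))]\le\frac1{\det Q_-}\int_E\E\big[h(Y(0))\,\varrho_{Q_+}(z,V)\big]\,\dd z ,
\end{equation}
with equality if $U=\frac12Q_+$ and $Q_-=Q_+$. Let $\nu^T_Q$ be the law of $Y(\phi_T)$ when $U=\frac12Q$. Comparing~\eqref{eq:palm} with its equality case gives
\begin{equation}\label{eq:domT}
   \mathrm{Law}(Y(\phi_T))\le\frac{\det Q_+}{\det Q_-}\,\nu^T_{Q_+}.
\end{equation}

Next, write $V=J(Y(0))+V^\perp$, where $J\colon\cY\to\CB$ is linear and the Gaussian field $V^\perp$ is independent of $Y(0)$. By the equality case of~\eqref{eq:palm}, the density of $\nu^T_Q$ with respect to the law of $Y(0)$ is
\[
   y\mapsto\frac1{\det Q}\int_E\E\big[\varrho_Q(z,J(y)+V^\perp)\big]\,\dd z .
\]
By H\"older's inequality, $\varrho_Q$ is log-concave on $E\times\CB$. It is also continuous, and it is bounded by $C\exp(C|z|+C\|V\|_\CB)$, as one sees by restricting the integral to $|v|\le1$. So Lemma~\ref{lem:prekopa} shows that the density is log-concave. By Lemma~\ref{lem:contractive}, $\nu^T_Q$ is contractive.

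Finally let $T\to0$. The conditional law of $\phi_T$ concentrates on the compact set of maximizers of $V-U$. Thus $\nu^T_Q$ converges weakly to $\nu_Q$, and point i.\ follows from Lemma~\ref{lem:contractive}. For general $U$, the triples $(V,Y,\phi_T)$ are tight in $\CB\times C(E;\cY)\times E$. In any limit point $(V,Y,u)$, the point $u$ maximizes $V-U$, because the maximum is a continuous function of $V\in\CB$. The inequality~\eqref{eq:domT} passes to the limit, which proves point ii.
\end{proof}

We return to the potential $V$ of the previous subsection.

\begin{definition}
An operator $G\ge0$ on $\cH$ is \emph{elementary} if its range is finite-dimensional and consists of bounded functions. For $u\in\Ran G$ we write $|u|_G^2=\langle u,G^{-1}u\rangle$. The \emph{ground state} $u_G$ is the maximizer of $V(u)-\frac12|u|_G^2$ over $\Ran G$, and its \emph{force} is $f_G=\nabla V(u_G)$.
\end{definition}

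The Euler--Lagrange equation reads $u_G=Gf_G$. It is a regularized form of~\eqref{eq:main} when $G$ approximates $\beta(-\Delta)^{-1}$.

\begin{corollary}\label{cor:force}
Let $G$ be elementary and let $\cY\subset\cH$ be finite-dimensional.
\begin{enumerate}[i.]
\item The vector $P_\cY f_G$ is centered and its law is contractive. In particular, $\E\|Af_G\|^2\le\|A\|_{\HS}^2$ for every operator $A$ of finite rank.
\item If $G'\ge G$ is elementary and has the same range $E$ as $G$, then
\[
   \cW(P_\cY f_G,P_\cY f_{G'})^2\le2\log{\det}_E(G'G^{-1}).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:key} with $Y=P_\cY\nabla V$. Its assumptions hold by~\eqref{eq:variances}, \eqref{eq:symmetry} and~\eqref{eq:growth}. The force is centered by the reflection symmetry in~\eqref{eq:symmetry} and the uniqueness of the maximizer. The Poincar\'e inequality of Lemma~\ref{lem:contractive} bounds its covariance by the identity. For point ii., take $U=\frac12|\cdot|^2_{G'}$, $Q_-=(G')^{-1}$ and $Q_+=G^{-1}$, and use the transport inequality of Lemma~\ref{lem:contractive}.
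\end{proof}

\section{The continuum limit}\label{sec:continuum}

For an elementary $G$ and a bounded $w$, we introduce the maximal energy with shifted center,
\[
   M(G,w)=\max_{v\in\Ran G}\Big[V(w+v)-\frac12|v|_G^2\Big].
\]
By~\eqref{eq:symmetry}, $M(G,w)-V(w)$ has the law of $M(G,0)$. So $\E[M(G,w)]$ does not depend on $w$. This expectation need not stay bounded when the cutoff is removed, but the fluctuations around it are stable.

We will use the envelope theorem several times, in the following form. Let $F_t=\max_uH_t(u)$, where $H_t$ is $C^1$ in $t$ and the maximizers stay in a bounded set. Then $F$ is locally Lipschitz, and wherever it is differentiable we have $\partial_tF_t=(\partial_tH_t)(u)$ for every maximizer $u$. In all our applications, \eqref{eq:growth} shows that $F_t$ and its local Lipschitz constants have moments of all orders.

\begin{lemma}\label{lem:energy}
For elementary $G,G'$ and bounded $w,w'$ we have
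\begin{align}
   \Var\big(M(G',w')-M(G,w)\big)^{1/2}&\le\|G'-G\|_{\HS}+\|w'-w\|,\label{eq:HS}\\
   \Var\big(M(G,w)-M(G,0)\big)&\le\int_X\psi(w(x))\,\dd x.\label{eq:shift}
\end{align}
If $w\in\Ran G$, then also
\begin{equation}\label{eq:derivative}
   \E\big|M(G,w)-M(G,0)-\langle f_G,w\rangle\big|\le|w|_G^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $A=G'-G$, $G_t=G+tA$ and $w_t=w+t(w'-w)$. For $t\in(0,1)$ the range of $G_t$ is the fixed space $E=\Ran G+\Ran G'$. Let $v_t$ be the maximizer defining $M(G_t,w_t)$, and let $f_t=\nabla V(w_t+v_t)$. Then $G_t^{-1}v_t=P_Ef_t$, so that for almost every $t$
\[
   \partial_tM(G_t,w_t)=\frac12\langle f_t,Af_t\rangle+\langle f_t,w'-w\rangle .
\]
By~\eqref{eq:symmetry}, $f_t$ has the law of $f_{G_t}$. Corollary~\ref{cor:force} and the Poincar\'e inequality bound the standard deviation of the right hand side by
\[
   \big(\E\|Af_t+w'-w\|^2\big)^{1/2}\le\|A\|_{\HS}+\|w'-w\| .
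\]
The formula $M(G_t,w_t)=\max_{h\in E}[V(w_t+G_t^{1/2}h)-\frac12\|h\|^2]$ and~\eqref{eq:growth} show that $t\mapsto M(G_t,w_t)$ is continuous on $[0,1]$, almost surely and in $L^2(\Omega)$. Integrating in $t$ gives~\eqref{eq:HS}.

For~\eqref{eq:shift} we interpolate the potential instead. Let $Z(u)=V(u+w)-V(u)$, let $V_t=V+tZ$, and let $u_t$ maximize $V_t-\frac12|\cdot|_G^2$. Then $M(G,w)-M(G,0)=\int_0^1Z(u_t)\,\dd t$. We apply Lemma~\ref{lem:key} to the potential $V_t-V_t(0)$, with $Y$ the multiple of $Z$ which has variance one. This gives $\Var Z(u_t)\le\Var Z(0)=\int\psi(w)$, and~\eqref{eq:shift} follows. If $\Var Z(0)=0$ there is nothing to prove.

Finally let $w\in\Ran G$. Choosing $v=u_G-w$ in the definition of $M(G,w)$ shows that
\[
   M(G,w)-M(G,0)-\langle f_G,w\rangle+\frac12|w|_G^2\ge0 .
\]
The left hand side has expectation $\frac12|w|_G^2$, which implies~\eqref{eq:derivative}.
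\end{proof}

Elementary operators are dense among the positive Hilbert--Schmidt operators, and we can now pass to the limit.

\begin{theorem}\label{thm:continuum}
Let $G\ge0$ be a Hilbert--Schmidt operator on $\cH$, and let $G_j$ be elementary operators with $\|G_j-G\|_{\HS}\to0$. Then
\begin{enumerate}[i.]
\item $u_{G_j}$ converges in $L^2(\Omega;\cH)$ to a limit $u_G$;
\item $M(G_j,0)-\E[M(G_j,0)]$ converges in $L^2(\Omega)$;
\item for every $g\in\overline{\Ran G}$, $\langle f_{G_j},g\rangle$ converges in $L^2(\Omega)$ to a limit $\langle f_G,g\rangle$.
\end{enumerate}
The limits do not depend on the sequence $(G_j)$. We have $\langle u_G,g\rangle=\langle f_G,Gg\rangle$ for all $g\in\cH$. For every finite-dimensional $\cY\subset\overline{\Ran G}$, the vector $P_\cY f_G$ is centered and its law is contractive.
\end{theorem}

\begin{proof}
Point ii.\ is immediate from~\eqref{eq:HS}. Fix $g\in\cH$ and $s>0$. By~\eqref{eq:HS}, the centered variables $Z_j(s)=M(G_j,sG_jg)-M(G_j,0)$ form a Cauchy sequence in $L^2(\Omega)$. By~\eqref{eq:derivative},
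\[
   \E\big|s^{-1}Z_j(s)-\langle u_{G_j},g\rangle\big|\le s\,\langle g,G_jg\rangle .
\]
Since $s$ is arbitrary, $\langle u_{G_j},g\rangle$ is Cauchy in $L^1(\Omega)$. It equals $\langle f_{G_j},G_jg\rangle$, so it is bounded in $L^4(\Omega)$ by Lemma~\ref{lem:contractive}, and it is Cauchy in $L^2(\Omega)$. For an orthogonal projection $P$ of finite rank, Corollary~\ref{cor:force} gives
\[
   \limsup_{j\to\infty}\E\|(1-P)u_{G_j}\|^2\le\|(1-P)G\|_{\HS}^2 ,
\]
which can be made arbitrarily small. This proves point i.

For $g,h\in\cH$, the difference $\langle f_{G_j},g\rangle-\langle u_{G_j},h\rangle$ has $L^2(\Omega)$ norm at most $\|g-G_jh\|$. Point iii.\ and the relation between $u_G$ and $f_G$ follow. Interlacing two sequences shows that the limits do not depend on the sequence. Contractive laws are closed under weak limits, which gives the last claim.
\end{proof}

Two properties pass from elementary operators to the limit. The construction commutes with isomorphisms of measure spaces. And if $G$ is a direct sum of operators living on disjoint subsets of $X$, then $u_G$ is made of the ground states of the summands.

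\begin{remark}
The theorem requires neither locality nor scaling. It applies to $(-\Delta)^{-s}$ on the torus (with the constant mode removed) whenever $4s>d$, which is the full subcritical range. It also applies to the inverse of any symmetric uniformly elliptic operator in divergence form, with bounded measurable coefficients and Dirichlet conditions, on any bounded open set in dimension $d\le3$. Indeed, by the min-max principle, the $j$-th eigenvalue of such an operator is at least $cj^{2/d}$.
\end{remark}

\section{Stability of local statistics}\label{sec:local}

The estimate~\eqref{eq:HS} is of no use in a large volume, because the Hilbert--Schmidt distance between two regularizations grows with the volume. Indeed, one expects that a small change of $G$ everywhere can move the ground state to a different part of the medium. We therefore compare laws and no longer compare the ground states themselves.

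The statistics that we consider are of the form $\Phi(S^*f_G)$. Here $S\colon\R^r\to\cH$ is a linear map whose range consists of bounded functions, $\Phi\in C^2(\R^r)$, and
\begin{equation}\label{eq:normalization}
   \|S\|_{\op}\le1,\qquad|\nabla\Phi|\le\sqrt r,\qquad\|\nabla^2\Phi\|_{\op}\le1 .
\end{equation}
One should think of $r$ as proportional to the volume, and of $\Phi$ as a sum of translates of one local observable. The idea is to add a small multiple of $\Phi$ to the energy. This destroys the shift symmetry of the problem, but point ii.\ of Lemma~\ref{lem:key} still controls the law of the force.

\begin{lemma}\label{lem:small}
Assume~\eqref{eq:normalization}. Let $G,G'$ be elementary with $G,G'\ge\lambda SS^*$ for some $\lambda>0$, and set $A=G'-G$. Then for all $\kappa\in(0,1/2]$
\[
   \big|\E[\Phi(S^*f_G)]-\E[\Phi(S^*f_{G'})]\big|\le6\sqrt\kappa\,r+5\sqrt{\frac r\kappa}\,\frac{\|A\|_{\HS}}\lambda+13\,r\,\frac{\|A\|_{\op}}\lambda .
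\]
\end{lemma}

\begin{proof}
For $t\in[0,1]$ let $G_t=G+tA$ and $D_t=G_t-\lambda SS^*$. The operator $D_t$ is elementary. For $\sigma\in\{0,\kappa\}$ define
\[
   \Gamma_t(\sigma)=\E\max_{v\in\Ran D_t,\ b\in\R^r}\Big[V(v+Sb)-\frac12|v|^2_{D_t}-\frac{|b|^2}{2\lambda}+\sigma\lambda\,\Phi(b/\lambda)\Big].
\]
We apply Lemma~\ref{lem:key} on the space $\Ran D_t\times\R^r$, to the potential $V(v+Sb)$ and to $Y=P_\cY\nabla V(v+Sb)$, where $\cY=\Ran G+\Ran G'$. For both values of $\sigma$, the deterministic part of the energy is $-U$ with
\[
   Q_-\le\nabla^2U\le Q_+,\qquad Q_\pm=D_t^{-1}\oplus\frac{1\pm\kappa}\lambda\,\mathrm{Id},\qquad \frac{\det Q_+}{\det Q_-}=\Big(\frac{1+\kappa}{1-\kappa}\Big)^r\le e^{3\kappa r}.
\]
So there are maximizers $(v_\sigma,b_\sigma)$ at which the values $Y_\sigma$ of $Y$ have laws bounded by $e^{3\kappa r}\nu_{Q_+}$. The measure $\nu_{Q_+}$ is contractive and is the same for both $\sigma$. By Lemma~\ref{lem:contractive} and the triangle inequality,
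\begin{equation}\label{eq:W}
   \cW(Y_0,Y_\kappa)\le2\sqrt{6\kappa r}\le5\sqrt{\kappa r}.
\end{equation}
The minimum of $|v|_{D_t}^2+|b|^2/\lambda$ under the constraint $v+Sb=u$ is $|u|^2_{G_t}$. Hence $v_0+Sb_0=u_{G_t}$ and $Y_0=P_\cY f_{G_t}$. The first order conditions are
\[
   v_\sigma=D_tY_\sigma,\qquad b_\sigma/\lambda=S^*Y_\sigma+\sigma\nabla\Phi(b_\sigma/\lambda).
\]

Set $q_t=(\Gamma_t(\kappa)-\Gamma_t(0))/(\kappa\lambda)$. Using each maximizer as a competitor in the other problem, we get
\[
   \E[\Phi(b_0/\lambda)]\le q_t\le\E[\Phi(b_\kappa/\lambda)] .
\]
The left hand side equals $\E[\Phi(S^*f_{G_t})]$. The right hand side is at most $\E[\Phi(S^*Y_\kappa)]+\kappa r$, by the first order condition and~\eqref{eq:normalization}. So~\eqref{eq:W} yields
\begin{equation}\label{eq:q}
   0\le q_t-\E[\Phi(S^*f_{G_t})]\le\kappa r+\sqrt r\cdot5\sqrt{\kappa r}\le6\sqrt\kappa\,r .
\end{equation}

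It remains to compare $q_0$ and $q_1$. As in the proof of Lemma~\ref{lem:energy}, $\Gamma_t(\sigma)$ is continuous for $t\in[0,1]$ and locally Lipschitz on $(0,1)$, where $\Ran D_t$ is constant. By the envelope theorem and Fubini's theorem, $\partial_t\Gamma_t(\sigma)=\frac12\E\langle Y_\sigma,AY_\sigma\rangle$ for almost every $t$. Couple $Y_0$ and $Y_\kappa$ optimally, and recall from Corollary~\ref{cor:force} that $\E\|AY_0\|^2\le\|A\|^2_{\HS}$. Then
\begin{align*}
   \kappa\lambda\,|\partial_tq_t|&=\Big|\E\langle Y_\kappa-Y_0,AY_0\rangle+\frac12\E\langle Y_\kappa-Y_0,A(Y_\kappa-Y_0)\rangle\Big|\\
   &\le5\sqrt{\kappa r}\,\|A\|_{\HS}+13\,\kappa r\,\|A\|_{\op}.
\end{align*}
Integrate in $t$, and use~\eqref{eq:q} at $t=0$ and $t=1$.
\end{proof}

Lemma~\ref{lem:small} handles the small eigenvalues of $G'-G$. The large ones are handled by the determinant bound of Corollary~\ref{cor:force}. Together they give our main estimate.

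\begin{theorem}\label{thm:stability}
Assume~\eqref{eq:normalization}, and let $G,G'$ be Hilbert--Schmidt operators with $G,G'\ge\lambda SS^*$ for some $\lambda>0$. Then
\[
   \frac1r\,\big|\E[\Phi(S^*f_G)]-\E[\Phi(S^*f_{G'})]\big|\le60\,\bigg(\frac1r\,\ell\Big(\frac{G'-G}\lambda\Big)\bigg)^{1/4}.
\]
\end{theorem}

\begin{proof}
The assumption implies that $\Ran S$ lies in the closures of both ranges, so the left hand side is defined. Approximate $G-\lambda SS^*$ and $G'-\lambda SS^*$ by elementary operators. By Theorem~\ref{thm:continuum} and the continuity of $\ell$ in the Hilbert--Schmidt norm, it suffices to treat elementary $G$ and $G'$.

Let $A=G'-G$ and $\delta=\ell(A/\lambda)/r$. We may assume that $0<\delta\le1$, because $|\E[\Phi(S^*f_G)]-\Phi(0)|\le r$ by Corollary~\ref{cor:force}. Let $A_\pm$ be the positive and negative parts of $A$. We can compare both $G$ and $G'$ with $G+A_+=G'+A_-$, and $\ell(A_\pm/\lambda)\le\delta r$. So it suffices to prove the bound $30\,\delta^{1/4}$ when $A\ge0$ and $\ell(A/\lambda)\le\delta r$.

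Let $a_i\ge0$ be the eigenvalues of $A/\lambda$. Set $\theta=\delta^{1/4}$ and split
\[
   A=A_1+A_2,\qquad A_1=\min\{A,\theta\lambda\},\qquad A_2=(A-\theta\lambda)_+ .
\]
We have $\|A_1\|_{\op}\le\theta\lambda$. Since $\min\{a,\theta\}^2\le2\log(1+a^2)$, we also have $\|A_1\|_{\HS}^2\le2\lambda^2\delta r$. Lemma~\ref{lem:small} with $\kappa=\sqrt\delta/2$ shows that passing from $G$ to $G+A_1$ changes the expectation of $\Phi$ by at most $(6+10+13)\,\delta^{1/4}r$.

The operators $G+A_1$ and $G+A$ have the same range. If $P$ is the projection onto $\Ran A_2$, then $G+A_1\ge\theta\lambda P$, and therefore $P(G+A_1)^{-1}P\le(\theta\lambda)^{-1}P$. It follows that
\begin{align*}
   \log\det\big((G+A)(G+A_1)^{-1}\big)&=\log\det\big(1+A_2^{1/2}(G+A_1)^{-1}A_2^{1/2}\big)\le\sum_{i:\,a_i>\theta}\log\frac{a_i}\theta\\
   &\le\frac12\sum_i\log\Big(1+\frac{a_i^2}{\theta^2}\Big)\le\frac1{2\theta^2}\sum_i\log(1+a_i^2)\le\frac{\delta r}{2\theta^2}.
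\end{align*}
By point ii.\ of Corollary~\ref{cor:force}, passing from $G+A_1$ to $G+A$ changes the expectation of $\Phi$ by at most $\sqrt r\cdot\sqrt{\delta r}/\theta=\delta^{1/4}r$.
\end{proof}

\begin{remark}
The bound does not change if $G$, $G'$ and $\lambda$ are multiplied by the same constant. This is why the coupling $\beta$ will play no role in the next section.
\end{remark}

\section{The infinite volume limit}\label{sec:infinite}

Let $d\le3$. We write $G_{L,m}=(m^2-\Delta)^{-1}$ on $\T^d_L$ and $G_{L,m,K}=\Pi_KG_{L,m}$, where $\Pi_K$ is the projection onto the frequencies $|k|\le K$. We write $G^D_{L,m}$ for $(m^2-\Delta)^{-1}$ on $(0,L)^d$ with Dirichlet boundary conditions. All these operators act on each component separately, and they are Hilbert--Schmidt. The function $u_{L,m,K}$ of the introduction is the ground state of $\beta G_{L,m,K}$, so point i.\ of Theorem~\ref{thm:intro} is a special case of Theorem~\ref{thm:continuum}.

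Let $f_{L,m,K}$ be the force associated with $\beta G_{L,m,K}$, and let $f^D_L$ be the one associated with $\beta G^D_{L,0}$. Limits without further specification are taken as $L,K\to\infty$ and $m\to0$ with $mL\ge1$.

\subsection{Reduction to a fixed cube}

An \emph{observable} is a function
\[
   O(f)=\phi\big(\langle f,g_1\rangle,\dots,\langle f,g_q\rangle\big),
\]
where $g_1,\dots,g_q\in C_c^\infty(\R^d;\R^n)$ are orthonormal, and $\phi\in C^2(\R^q)$ is bounded and satisfies $|\nabla\phi|\le1$ and $\|\nabla^2\phi\|_{\op}\le1$. We write $O_x$ for the observable built from the translates $g_i(\cdot-x)$. Fix $h$ such that the $g_i$ are supported in the open ball of radius $h/2$, and set
\[
   \lambda^{-1}=1+\sum_{i=1}^q\|\nabla g_i\|^2 .
\]

Let $\cX$ be a finite set of points at mutual distance at least $h$, such that the balls of radius $h/2$ around them lie in the domain. The translates $g_i(\cdot-x)$, $x\in\cX$, are orthonormal and define an isometry $S\colon\R^r\to\cH$ with $r=q|\cX|$. Then $\sum_{x\in\cX}O_x(f)=\Phi(S^*f)$ for a function $\Phi$ satisfying~\eqref{eq:normalization}. For $m\le1$ we have $\|(m^2-\Delta)^{1/2}S\|_{\op}^2\le\lambda^{-1}$, and therefore
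\begin{equation}\label{eq:lower}
   (m^2-\Delta)^{-1}\ge\lambda SS^*
\end{equation}
on the torus, on the cube with Dirichlet conditions, and on $\R^d$. By Theorem~\ref{thm:stability}, any two Hilbert--Schmidt operators $G,G'\ge\lambda SS^*$ satisfy, for all $\beta>0$,
\begin{equation}\label{eq:average}
   \Big|\frac1{|\cX|}\sum_{x\in\cX}\big(\E[O_x(f_{\beta G})]-\E[O_x(f_{\beta G'})]\big)\Big|\le60\,q\,\bigg(\frac{\ell((G'-G)/\lambda)}{|\cX|}\bigg)^{1/4}.
\end{equation}

We now define the finite system with which everything will be compared. For $m_0\in(0,1]$, let $\mathsf g_{m_0}$ be the Green function of $m_0^2-\Delta$ on $\R^d$. It is square integrable and decays exponentially. Let $\cC$ be a cube of side $R\in h\N$, in any orientation. Let $\cX_\cC$ be the set of centers of its $(R/h)^d$ subcubes of side $h$, and let $G_{\cC,m_0}$ be the operator on $L^2(\cC;\R^n)$ with kernel $\mathsf g_{m_0}(x-y)$. Define
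\[
   \overline O(\cC,m_0,\beta)=\frac1{|\cX_\cC|}\sum_{x\in\cX_\cC}\E\big[O_x(f_{\beta G_{\cC,m_0}})\big].
\]
The errors will be expressed through
\[
   \delta_1(m_0)=\int_{\R^d}\log\Big(1+\frac{m_0^4}{\lambda^2|k|^4(|k|^2+m_0^2)^2}\Big)\dd k,\qquad\delta_2(m_0,R)=\int_{\R^d}\mathsf g_{m_0}(z)^2\min\Big\{1,\frac{|z|}R\Big\}\,\dd z .
\]
By dominated convergence, $\delta_1(m_0)\to0$ as $m_0\to0$, and $\delta_2(m_0,R)\to0$ as $R\to\infty$ for fixed $m_0$.

\begin{lemma}\label{lem:cube}
For every observable $O$ there is a constant $C$, independent of $\beta$, $\cC$ and $m_0$, such that
\[
   \limsup\big|\E[O(f_{L,m,K})]-\overline O(\cC,m_0,\beta)\big|\le C\big(\delta_1(m_0)^{1/4}+\delta_2(m_0,R)^{1/4}\big).
\]
The same bound holds with $\E[O(f_{L,m,K})]$ replaced by $L^{-d}\int_{(0,L)^d}\E[O_x(f^D_L)]\,\dd x$.
\end{lemma}

\begin{proof}
Tile $\R^d$ with translates of $\cC$, and keep the tiles $\cC_j$ which are contained in $(0,L)^d$. Let $\cX$ be the union of the sets $\cX_{\cC_j}$, so that $|\cX|=(L/h)^d(1+O(R/L))$. On the torus $\E[O_x(f_{L,m,K})]$ does not depend on $x$, so we may average it over $\cX$. We change the operator in three steps, and all estimates are uniform in the position of the tiling.

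First we remove the cutoff $K$. By~\eqref{eq:lower}, both $G_{L,m,K}$ and $G_{L,m}$ are bounded from below by $\lambda(\Pi_KS)(\Pi_KS)^*$. Moreover, $\|G_{L,m}-G_{L,m,K}\|_{\HS}^2\lesssim L^dK^{d-4}$. We apply Theorem~\ref{thm:stability} with $\Pi_KS$ in place of $S$. Replacing $g_i$ by $\Pi_Kg_i$ changes the expectation of each $O_x$ by $O(K^{-1})$, because the covariance of the force is at most the identity. So we can pass from $G_{L,m,K}$ to $G_{L,m}$ with an error which tends to zero. In the Dirichlet case this step is not needed.

Next we raise the mass to $m_0$. For $m\le m_0$, the eigenvalue of $G_{L,m}-G_{L,m_0}$ at a frequency $k\neq0$ lies between $0$ and $m_0^2|k|^{-2}(|k|^2+m_0^2)^{-1}$, which is decreasing in $|k|$. The eigenvalue at $k=0$ is at most $L^2$. Comparing sums with integrals, we get
\[
   L^{-d}\,\ell\big((G_{L,m}-G_{L,m_0})/\lambda\big)\lesssim\delta_1(m_0)+L^{-d}\log L .
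\]
The same holds for $G^D_{L,0}-G^D_{L,m_0}$, whose frequencies are $k\in(\pi/L)\{1,2,\dots\}^d$. By~\eqref{eq:average}, this step costs at most $C\delta_1(m_0)^{1/4}$ in the limit.

Finally we decouple the tiles. Let $G^\oplus=\bigoplus_jG_{\cC_j,m_0}$, extended by zero outside the tiles. Restricting the inequality~\eqref{eq:lower} on $\R^d$ to each tile shows that $G^\oplus\ge\lambda SS^*$. The kernels of $G_{L,m_0}$ and $G^D_{L,m_0}$ are given by the method of images: each equals $\mathsf g_{m_0}(x-y)$ plus a signed sum of terms $\mathsf g_{m_0}(x-y^*)$, where the maps $y\mapsto y^*$ send $(0,L)^d$ isometrically onto the other cubes of the grid of mesh $L$. The $L^2(\dd y)$ norm of this signed sum is bounded, and it tends to zero as the distance from $x$ to the boundary grows. So the images contribute $o(L^d)$ to the squared Hilbert--Schmidt norm. For a given $z$, the proportion of points $x\in(0,L)^d$ such that $x$ and $x-z$ are not in the same tile $\cC_j$ is at most $C\min\{1,|z|/R\}+O(R/L)$. Hence
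\[
   \limsup_{L\to\infty}L^{-d}\|G_{L,m_0}-G^\oplus\|_{\HS}^2\lesssim\delta_2(m_0,R),
\]
and likewise for $G^D_{L,m_0}$. By~\eqref{eq:average}, this step costs at most $C\delta_2(m_0,R)^{1/4}$ in the limit.

For the operator $\beta G^\oplus$, the average of $\E[O_x]$ over $\cX$ is exactly $\overline O(\cC,m_0,\beta)$. This proves the first claim. In the Dirichlet case we have bounded the average over $\cX$ for every position of the tiling. Averaging over this position turns it into the average over $(0,L)^d$, up to an error $O(R/L)$.
\end{proof}

The quantity $\overline O(\cC,m_0,\beta)$ depends neither on the cutoffs nor on the boundary conditions. This leads to the following statement, which contains points ii.--iv.\ of Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:infinite}
There is a random tempered distribution $f$ on $\R^d$ with the following properties.
\begin{enumerate}[i.]
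\item For every $g\in C_c^\infty(\R^d;\R^n)$, both $\langle f_{L,m,K},g\rangle$ and $\langle f_L^D,g(\cdot-x_L)\rangle$ converge in law to $\langle f,g\rangle$. Here $x_L$ is uniform in $(0,L)^d$ and independent of the noise.
\item For orthonormal $g_1,\dots,g_q$, the vector $(\langle f,g_i\rangle)_{i\le q}$ is centered and its law is contractive.
\item The law of $f$ is invariant under the isometries of $\R^d$, and it is ergodic under translations.
\item For $\varphi$ as in Theorem~\ref{thm:intro}, $\langle u_{L,m,K},\varphi\rangle$ converges in law to $\beta\langle f,(-\Delta)^{-1}\varphi\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
The bound in Lemma~\ref{lem:cube} can be made arbitrarily small by choosing first $m_0$ and then $R$. So $\E[O(f_{L,m,K})]$ converges for every observable, and the Dirichlet averages have the same limit. In particular, $\chi(g)=\lim\E[e^{i\langle f_{L,m,K},g\rangle}]$ exists for all $g\in C_c^\infty$. It is positive definite and satisfies $|\chi(g)-\chi(g')|\le\|g-g'\|$. By Minlos' theorem, it is the characteristic functional of a random tempered distribution $f$. This proves point i. Point ii.\ follows from Corollary~\ref{cor:force} and Lemma~\ref{lem:contractive}. It allows us to define $\langle f,g\rangle$ for all $g\in L^2$ by continuity.

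Translation invariance is inherited from the torus. Let $\mathsf R$ be an orthogonal map, and let $O^{\mathsf R}$ be the observable built from the functions $g_i\circ\mathsf R^{-1}$. Since $\mathsf g_{m_0}$ is radial, we have $\overline{O^{\mathsf R}}(\mathsf R\cC,m_0,\beta)=\overline O(\cC,m_0,\beta)$. Lemma~\ref{lem:cube} holds for cubes of any orientation, so $\E[O^{\mathsf R}(f)]=\E[O(f)]$.

For $\cX$ as above, the Poincar\'e inequality bounds the variance of $|\cX|^{-1}\sum_{x\in\cX}O_x(f)$ by $|\cX|^{-1}$. A bounded translation invariant function of $f$ has the same covariance with this average as with $O(f)$, so this covariance vanishes. The observables span a dense subspace of $L^2$, which proves ergodicity.

For point iv., recall that $\langle u_{L,m,K},\varphi\rangle=\beta\langle f_{L,m,K},G_{L,m,K}\varphi\rangle$. For $g\in C_c^\infty$ and large $L$, Parseval's identity gives
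\[
   \|G_{L,m,K}\varphi-g\|^2_{L^2(\T^d_L)}=\frac1{L^d}\sum_{k\in(2\pi/L)\Z^d}\Big|\frac{\mathbf 1_{|k|\le K}\,\hat\varphi(k)}{|k|^2+m^2}-\hat g(k)\Big|^2 .
\]
We have $\hat\varphi(0)=0$. The function $|\hat\varphi(k)|^2|k|^{-4}$ is bounded by $C\min\{|k|^{-2},|k|^{-4}\}$ if $d=3$, and by $C\min\{1,|k|^{-4}\}$ if $d\le2$. So the sum converges to $\|(-\Delta)^{-1}\varphi-g\|^2_{L^2(\R^d)}$, which can be made arbitrarily small. The covariance of the force is at most the identity, so point iv.\ follows from point i.
\end{proof}

\subsection{Small and large scales}

It remains to prove point v.\ of Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:scales}
Let $g\in C_c^\infty(\R^d;\R^n)$ and $g_\varepsilon=g(\cdot/\varepsilon)$. As $\varepsilon\to0$, the variable $\varepsilon^{-d/2}\langle f,g_\varepsilon\rangle$ converges in law to a centered Gaussian with variance $\int g\cdot\Sigma g$. As $\varepsilon\to\infty$, it converges to zero in $L^1(\Omega)$.
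\end{theorem}

\begin{proof}
Write $f^\beta$ to show the dependence on the coupling. The change of variables $x=\varepsilon x'$ multiplies the potential by $\varepsilon^{d/2}$, in law, and the elastic energy by $\varepsilon^{d-2}$. It turns the parameters $(L,m,K)$ into $(L/\varepsilon,\varepsilon m,\varepsilon K)$. Therefore $\varepsilon^{-d/2}\langle f^\beta,g_\varepsilon\rangle$ has the law of $\langle f^{\beta'},g\rangle$ with $\beta'=\varepsilon^{2-d/2}\beta$. For the first claim we have to show that $f^\beta$ converges to a white noise with covariance $\Sigma$ as $\beta\to0$.

Fix an observable $O$. By Lemma~\ref{lem:cube}, we can choose $\cC$ and $m_0$ such that $\E[O(f^\beta)]$ is close to $\overline O(\cC,m_0,\beta)$, uniformly in $\beta$. By~\eqref{eq:average}, we can then replace $G_{\cC,m_0}$ by a nearby elementary operator $G\ge\lambda SS^*$, again with an error which is small uniformly in $\beta$. As $\beta\to0$ we have $u_{\beta G}\to0$ almost surely, by~\eqref{eq:growth}. So $S^*f_{\beta G}$ converges to $S^*\nabla V(0)$, and $\nabla V(0)$ is a white noise with covariance $\Sigma$.

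For the second claim, apply~\eqref{eq:derivative} and~\eqref{eq:shift} with $G=\beta G_{L,m,K}$ and $w=s\Pi_Kg_\varepsilon$, where $s>0$. The function $\sqrt\psi$ is $1$-Lipschitz, so we can remove the cutoffs and obtain
\[
   \varepsilon^{-d/2}\,\E|\langle f,g_\varepsilon\rangle|\le\Big(\int\frac{\psi(sg(x))}{s^2}\,\dd x\Big)^{1/2}+\frac s\beta\,\varepsilon^{d/2-2}\,\|\nabla g\|^2 .
\]
The last term vanishes as $\varepsilon\to\infty$, because $d\le3$. The first term vanishes as $s\to\infty$ by dominated convergence, since $s^{-2}(1-\cos(s\,p\cdot y))$ tends to zero and is bounded by $|p|^2|y|^2/2$.
\end{proof}

\subsection{The lattice model}

The restriction $d\le3$ in Theorem~\ref{thm:infinite} came only from high frequencies, and it disappears on the lattice. Let $X$ be a finite subset of $\Z^d$, or a discrete torus, with the counting measure. Then $V(u)=\sum_xW(x,u(x))$, where the fields $W(x,\cdot)$ are independent and identically distributed. Every positive operator is elementary, and the force is the function $x\mapsto\nabla_yW(x,u(x))$. We now write $\Delta$ for the discrete Laplacian.

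\begin{theorem}\label{thm:lattice}
Let $d,n\ge1$ and $\beta>0$, and assume~\eqref{eq:mu}. Let $u_{L,m}$ be the ground state of $\beta(m^2-\Delta)^{-1}$ on $(\Z/L\Z)^d$. As $L\to\infty$ and $m\to0$ with $mL\ge1$, its force converges in law to a stationary ergodic field on $\Z^d$ with contractive finite-dimensional marginals. The massless Dirichlet ground state on $\{1,\dots,L-1\}^d$, seen from a uniformly chosen site, has the same limiting force. If $d\ge3$, then $\nabla u_{L,m}$ converges in law, and if $d\ge5$, then so does $u_{L,m}$.
\end{theorem}

\begin{proof}
We repeat the proofs of Lemma~\ref{lem:cube} and Theorem~\ref{thm:infinite} with finitely supported $g_i$, lattice cubes parallel to the axes, and $\lambda=(1+4d)^{-1}$. The first step of Lemma~\ref{lem:cube} is not needed. In the second step, the symbol of $-\Delta$ is comparable to $|k|^2$, and the integral defining $\delta_1$ is over $[-\pi,\pi]^d$. So $\delta_1(m_0)$ is finite and tends to zero in every dimension. In the third step, the massive lattice Green function is bounded and decays exponentially, and the method of images applies unchanged. The proofs of contractivity and ergodicity are the same as before. The argument for point iv.\ of Theorem~\ref{thm:infinite} applies to a finitely supported $\varphi$ if $d\ge5$, and to one with zero sum if $d\ge3$. In these cases $|\hat\varphi(k)|^2|k|^{-4}$ is bounded by $C|k|^{-4}$ and $C|k|^{-2}$ respectively, which are integrable near the origin.
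\end{proof}

\appendix

\section{Log-concave measures}\label{sec:app}

We use three classical results.
\begin{itemize}
\item[--] Pr\'ekopa's theorem~\cite{Pre73}: if $F$ is log-concave on $\R^a\times\R^b$, then $y\mapsto\int F(y,z)\,\dd z$ is log-concave.
\item[--] Caffarelli's theorem~\cite{Caf00}: a probability measure which has a log-concave density with respect to the standard Gaussian measure $\gamma$ is the image of $\gamma$ under a $1$-Lipschitz map.
\item[--] Talagrand's inequality~\cite{Tal96}: $\cW(\nu,\gamma)^2\le2\int\log(\dd\nu/\dd\gamma)\,\dd\nu$ for every probability measure $\nu\ll\gamma$.
\end{itemize}

\begin{lemma}\label{lem:contractive}
A probability measure is contractive if it has a log-concave density with respect to a centered Gaussian measure whose covariance is at most the identity. A weak limit of contractive measures is contractive. If the law $\nu$ of $Y$ is contractive, then:
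\begin{enumerate}[i.]
\item $\Var\phi(Y)\le\E|\nabla\phi(Y)|^2$ for every $\phi\in C^1$ of polynomial growth;
\item $\E|e\cdot(Y-\E[Y])|^4\le C$ for every unit vector $e$, with a universal constant $C$;
\item every probability measure $\nu'\le e^H\nu$ satisfies $\cW(\nu',\nu)^2\le2H$.
\end{enumerate}
\end{lemma}

\begin{proof}
A centered Gaussian measure whose covariance is at most the identity is the image of $\gamma$ under a linear contraction. Pulling the density back by this map and applying Caffarelli's theorem gives the first claim. If $T_j$ are $1$-Lipschitz maps and the images of $\gamma$ under them converge weakly, then $T_j(0)$ is bounded. So a subsequence of $(T_j)$ converges locally uniformly, which gives the second claim.

Now let $\nu$ be the image of $\gamma$ under the $1$-Lipschitz map $T$. Points i.\ and ii.\ follow from the Gaussian Poincar\'e and concentration inequalities, applied to $\phi\circ T$ and to $e\cdot T$. For point iii., note that $\nu'$ is the image under $T$ of the measure $((\dd\nu'/\dd\nu)\circ T)\,\gamma$. This measure is bounded by $e^H\gamma$, so Talagrand's inequality applies to it, and $T$ does not increase $\cW$.
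\end{proof}

\begin{lemma}\label{lem:prekopa}
Let $Z$ be a centered Gaussian vector in a separable Banach space $\CB$, and let $J\colon\cY\to\CB$ be linear. Let $\varrho\colon E\times\CB\to(0,\infty)$ be continuous and log-concave, with $\varrho(z,V)\le C\exp(C|z|+C\|V\|_\CB)$. Then $y\mapsto\int_E\E[\varrho(z,J(y)+Z)]\,\dd z$ is log-concave.
\end{lemma}

\begin{proof}
We can write $Z=\sum_i\zeta_ie_i$ with independent standard Gaussians $\zeta_i$ and $e_i\in\CB$, where the series converges almost surely in $\CB$; see~\cite{Bog98}, Theorem~3.5.1. Let $Z_N$ be its partial sums. By Pr\'ekopa's theorem, $(y,z)\mapsto\E[\varrho(z,J(y)+Z_N)]$ is log-concave. By L\'evy's maximal inequality and Fernique's theorem, $\sup_N\|Z_N\|_\CB$ has Gaussian tails. So we can let $N\to\infty$ by dominated convergence, and the limit is log-concave. A second application of Pr\'ekopa's theorem takes care of the integral in $z$.
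\end{proof}

\end{document}
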